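# Knots which share a Dehn surgery with their mirror image

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a constant $Q$, independent of the knot, with the following property. If $p\ge 2$ and $q\ge Q$ are coprime, and a knot in $S^3$ has the same oriented $p/q$ surgery as its mirror image, then the knot is amphichiral. This proves the chirally cosmetic surgery conjecture for the pairs of slopes $\pm p/q$ in this range, and shows that one fixed Dehn surgery detects the chirality of every knot.

## §0 Introduction

Two Dehn surgeries on a knot $K\subseteq S^3$, along different slopes, are *purely cosmetic* if the resulting manifolds are homeomorphic preserving orientation, and *chirally cosmetic* if they are homeomorphic reversing it (see [BHW]). A recent preprint [OA] gives a proof that no non-trivial knot has purely cosmetic surgeries. Chirally cosmetic surgeries do occur. Mathieu [Ma] and Rong [Ro] found them on the $(2,n)$ torus knots, along slopes of the same sign. Also, if $\overline K$ denotes the mirror image of $K$, then $S^3_r(\overline K)=-S^3_{-r}(K)$, so on an amphichiral knot every pair of slopes $\pm r$ is chirally cosmetic. Ichihara, Ito and Saito [IIS] asked whether these are the only examples. The assertion that they are is known as the chirally cosmetic surgery conjecture.

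For the pair $\pm r$, the conjecture says that a chiral knot cannot share its $r$ surgery with its mirror image. Obstructions to chirally cosmetic surgeries have been obtained from Casson invariants [IIS], finite type invariants [It], and Heegaard Floer homology [Va]. These apply to those knots on which a suitable invariant is non-zero. Futer, Purcell and Schleimer [FPS2] have verified the conjecture for hyperbolic knots with at most 15 crossings.

For any *one* knot $K$, work of Lackenby [La2], completed by Sorya [So], shows that $S^3_{p/q}(K)$ determines $K$ when $q$ is large enough. How large depends on $K$. For a hyperbolic knot one arranges that the core of the surgery is the shortest closed geodesic, and so the bound involves the shortest geodesic of the knot complement [FPS1]. Some dependence on $K$ is unavoidable, since Hayden, Piccirillo and Wakelin [HPW] have shown that for every slope there are two distinct knots which share that surgery.

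In this paper we show that the dependence disappears when the two knots are mirror images. There is a constant $Q$ such that, for all knots $K$ and all coprime $p\ge2$ and $q\ge Q$,
$$S^3_{p/q}(K)\cong -S^3_{-p/q}(K)\quad\text{if and only if}\quad K\text{ is amphichiral.}$$
For $p=1$ and $q\ge Q$ we show that every such homeomorphism comes from a cyclic symmetry of the exterior of a link containing $K$. This is not the whole conjecture. We do not treat small denominators, or pairs of slopes other than $\pm r$, and we do not exclude the link symmetries which arise when $p=1$.

Our approach is to allow the homeomorphism to move the core of the surgery to some other short geodesic. We drill that geodesic out, then its image, and so on. Each drilling distorts the geometry, and there is no uniform bound on the number of steps. But at each step every cusp we have created has a filling which leads back to $S^3$, and the 6-theorem then restores the estimate we began with. The process therefore continues until it closes up, giving a link exterior with a cyclic symmetry. (Cyclic symmetries were used by Ichihara and Jong [IJ] in the other direction, to construct chirally cosmetic fillings of a hyperbolic manifold.) Finally, Minkowski's lemma on integer matrices of finite order shows that for $p\ge 2$ the link is $K$ alone.

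## §1 Lengths of slopes

Our 3-manifolds are compact, connected and orientable, with boundary a possibly empty union of tori. Such a manifold is *hyperbolic* if its interior has a complete hyperbolic metric of finite volume. This metric is unique up to isotopy, by Mostow rigidity together with [Wa] and [GMT]. We write $N(s)$ for the Dehn filling of $N$ along the slope $s$, and $\Delta(s,t)$ for the geometric intersection number of two slopes. The exterior of a knot $\sigma\subseteq X$ is written $X-\sigma$.

Let $T$ be a boundary torus of a hyperbolic manifold $N$. Scale the Euclidean metric on $T$ so that its shortest essential loop has length $1$, and let $|s|_N$ be the length of the slope $s$ in this metric. The area $A$ of this metric is at least $\sqrt3/2$. The *normalized length* of $s$ is $|s|_N/\sqrt A$.

The cusp cross-sections carrying these metrics bound embedded horocusps with pairwise disjoint interiors (see [Ad]). To recall why, put a cusp at $\infty$, with shortest translation $z\mapsto z+1$, so that its horoball lies above height $1$. By Shimizu's lemma, every element of $\pi_1(N)$ which moves $\infty$ has lower left entry of modulus at least $1$. Applying this to the shortest translation at any other parabolic fixed point shows that the horoball there has diameter at most $1$. We call these the *standard* horocusps. Each has volume $A/2\ge\sqrt3/4$.

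We will use three results on hyperbolic Dehn filling. The first is the 6-theorem of Agol and Lackenby, combined with geometrization and applied to the standard horocusps.

**Theorem [Ag], [La1].** *If some of the boundary tori of a hyperbolic manifold $N$ are filled along slopes $s$ with $|s|_N>6$, then the result is hyperbolic.*

The second is due to Hodgson and Kerckhoff.

**Theorem [HK1], [HK2].** *For every $\epsilon>0$ there is an $L$ with the following property. If $N$ is hyperbolic and $s$ is a slope of normalized length at least $L$ on one of its boundary tori, then $N(s)$ is hyperbolic, the core of the filling is isotopic to a geodesic of length less than $\epsilon$, and $\operatorname{vol}N-\operatorname{vol}N(s)<\epsilon$.*

The third is a form of the drilling theorem of Brock and Bromberg [BB], due to Futer, Purcell and Schleimer. A point is *$\delta$-thick* if no essential loop of length less than $\delta$ passes through it.

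**Theorem [FPS1, Theorem 1.2 and Corollary 7.20].** *There is an $\epsilon_0>0$ with the following property. If $\sigma$ is a simple closed geodesic of length at most $\epsilon_0$ in a hyperbolic manifold $X$, then $X-\sigma$ is hyperbolic, and:*

*(a) a simple closed geodesic of $X$ which is disjoint from $\sigma$, and has length $\ell\le\epsilon_0$, is isotopic in $X-\sigma$ to a geodesic of $X-\sigma$ of length at most $2\ell$;*

*(b) after an isotopy, the inclusion $X-\sigma\to X$ is a $2$-bilipschitz map from the $\frac25$-thick part of $X-\sigma$ into the $\frac13$-thick part of $X$.*

We take $\epsilon_0$ smaller than $1/10$ and than the Margulis constant, so that two simple closed geodesics of length at most $\epsilon_0$ are equal or disjoint. We now fix $\epsilon=\epsilon_0/2$, let $L$ be the corresponding constant of Hodgson and Kerckhoff, and set
$$Q=7\max\{L,62\}.$$
This is the constant of our theorem. The first of the two estimates we need is standard.

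**Lemma 1.** *Let $\mu$ and $s$ be slopes on a boundary torus of a hyperbolic manifold $N$, with $|\mu|_N\le6$ and $\Delta(\mu,s)\ge Q$. Then $|s|_N>61$, and $s$ has normalized length at least $L$.*

**Proof:** We have $QA\le\Delta(\mu,s)A\le|\mu|_N|s|_N\le6|s|_N$. Since $A\ge\sqrt3/2$, both $|s|_N$ and $|s|_N/\sqrt A$ are at least $Q/7$. ∎

**Lemma 2.** *Let $\sigma$ be a simple closed geodesic of length at most $\epsilon_0$ in a hyperbolic manifold $X$, and let $s$ be a slope on $\partial X$. If $|s|_X>61$, then $|s|_{X-\sigma}>6$.*

**Proof:** Suppose that $|s|_{X-\sigma}\le6$. In the cusp of $X-\sigma$ carrying $s$, take the cross-section at depth $\log2$ inside the standard horocusp. Its shortest essential loop has length $1/2$, and $s$ is represented on it by a loop of length at most $3$.

This cross-section is $\frac25$-thick. Indeed, an essential loop through one of its points either leaves the standard horocusp, and has length at least $2\log2$, or stays inside, and has length at least $2\sinh^{-1}(1/4)>2/5$. By (b), $s$ is therefore represented in $X$ by a loop of length at most $6$ through a $\frac13$-thick point $y$.

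Lift $y$ to $\tilde y\in\mathbb H^3$. The loop determines a parabolic element, conjugate to $s$, which moves $\tilde y$ by at most $6$. Consider the horosphere through $\tilde y$ centered at its fixed point. On this horosphere the element is a translation of length at most $2\sinh3$. Every non-trivial element of the same cusp subgroup translates it by at least $1/3$, because $y$ is $\frac13$-thick. Hence $|s|_X\le6\sinh3<61$. ∎

## §2 The construction

In this section $M$ is a hyperbolic manifold and $T$ is one of its boundary tori. We suppose that $\mu,\alpha,\beta$ are slopes on $T$ such that
$$M(\mu)\ \text{is not hyperbolic},\qquad \Delta(\mu,\alpha)\ge Q,\qquad\Delta(\mu,\beta)\ge Q,$$
and that $\phi:M(\alpha)\to M(\beta)$ is a homeomorphism. Let $c_\alpha$ and $c_\beta$ be the cores of the two fillings. A knot in $M$ lies in both $M(\alpha)$ and $M(\beta)$, so whenever the image of a knot under $\phi$ lies in $M$, we can apply $\phi$ again. We will isotope $\phi$ so that the successive images of $c_\alpha$ are disjoint and eventually arrive at $c_\beta$. All isotopies will be supported in the interior of $M(\beta)$.

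Put $\gamma_0=c_\alpha$. A *chain of length $n\geq0$* consists of disjoint knots $\gamma_1,\dots,\gamma_n$ in $M$, and a homeomorphism isotopic to $\phi$ (which we still call $\phi$), such that $\phi(\gamma_{i-1})=\gamma_i$ for $1\le i\le n$. We choose disjoint regular neighborhoods of the $\gamma_i$, beginning with the filling solid torus around $\gamma_0$, so that $\phi$ carries each to the next. Let
$$N_n=M-(\gamma_1\cup\dots\cup\gamma_n),$$
and let $T_0=T,T_1,\dots,T_n$ be the corresponding boundary tori. Using $\phi$, transport $\mu,\alpha,\beta$ to slopes $\mu_i,\alpha_i,\beta_i$ on $T_i$. Then $\alpha_i$ is the meridian of $\gamma_i$, and $\phi$ restricts to a homeomorphism
$$\phi:N_n(\alpha_n)\longrightarrow N_n(\beta_0), \tag{1}$$
which for $i<n$ carries $T_i$, with its three slopes, to $T_{i+1}$, with its three slopes.

The basic observation is that every $T_i$ can play the role of $T$. For each $i$ with $0\le i\le n$,
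$$N_n(\beta_0,\dots,\beta_{i-1},\mu_i,\alpha_{i+1},\dots,\alpha_n)\cong M(\mu). \tag{2}$$
For $i=0$ this holds because we are putting back the knots $\gamma_j$. For $i<n$, the homeomorphism (1) extends over the remaining fillings, and carries the $i$th manifold in (2) to the $(i+1)$st.

Call the chain *good* if $N_n$ is hyperbolic and $|\mu_i|_{N_n}\le6$ for all $i$. By Lemma 1, in a good chain each $\alpha_i$ and each $\beta_i$ has length greater than $61$, and normalized length at least $L$. The chain of length $0$ is good, by the 6-theorem.

Suppose that we have a good chain of length $n$, and put $X=N_n(\beta_0)$. By the theorem of Hodgson and Kerckhoff, $X$ is hyperbolic, and we may choose its metric so that $c_\beta$ is a geodesic of length less than $\epsilon$. By the same theorem, $\gamma_n$ is isotopic to a geodesic of length less than $\epsilon$ in $N_n(\alpha_n)$. By (1) and the uniqueness of the hyperbolic metric, $\phi(\gamma_n)$ is isotopic to such a geodesic in $X$. So after an isotopy supported in the interior of $X$, which does not disturb the chain, $\phi(\gamma_n)$ is a geodesic of length less than $\epsilon$. It is then equal to $c_\beta$, or disjoint from it.

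If $\phi(\gamma_n)=c_\beta$, we say that the chain *closes up*. Otherwise we push $\phi(\gamma_n)$ out of the filling solid torus, without crossing $c_\beta$, and call it $\gamma_{n+1}$. This gives a chain of length $n+1$, with
$$N_{n+1}=X-(c_\beta\cup\gamma_{n+1}).$$
We claim that this chain is good.

By part (a) of the drilling theorem, $\gamma_{n+1}$ is isotopic in $X-c_\beta=N_n$ to a geodesic of length less than $2\epsilon=\epsilon_0$. So $N_{n+1}$ is hyperbolic. By Lemma 2, the slopes $\alpha_i$ and $\beta_i$ have length greater than $6$ in $N_{n+1}$, for $0\le i\le n$.

In the same way, $c_\beta$ is isotopic in $X-\gamma_{n+1}$ to a geodesic of length less than $\epsilon_0$. The map $\phi$ is a homeomorphism from $N_n$ to $X-\gamma_{n+1}$ which carries $\alpha_n,\beta_n$ to $\alpha_{n+1},\beta_{n+1}$. These last two slopes therefore have length greater than $61$ in $X-\gamma_{n+1}$, and by Lemma 2 they have length greater than $6$ in $N_{n+1}$.

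If now some $\mu_i$ had length greater than $6$ in $N_{n+1}$, then all of the slopes in the corresponding filling (2) of $N_{n+1}$ would have length greater than $6$. The 6-theorem would make $M(\mu)$ hyperbolic, contrary to hypothesis. This proves the claim.

It remains to see that the process stops. For a good chain of length $n\ge1$ we have $N_n(\alpha_n)=N_{n-1}$, so $\operatorname{vol}N_n<\operatorname{vol}N_{n-1}+\epsilon$. Since $N_n$ contains at least $n+1$ standard horocusps, the chains that we build satisfy
$$\frac{\sqrt3}{4}\,(n+1)\le\operatorname{vol}N_n\le\operatorname{vol}M+n\epsilon .$$
As $\epsilon<\sqrt3/4$, this bounds $n$, and so one of the chains closes up. After a further isotopy, $\phi$ carries the neighborhood of $\gamma_n$ onto the filling solid torus around $c_\beta$, and so restricts to a homeomorphism from $N_n$ to itself. By Mostow rigidity, this homeomorphism acts with finite order on $H_1(\partial N_n)$. We have proved:

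**Proposition 3.** *Let $M,\mu,\alpha,\beta$ and $\phi$ be as above. After an isotopy of $\phi$ supported in the interior of $M(\beta)$, there is a $k\ge1$ such that $\phi(c_\alpha),\dots,\phi^{k-1}(c_\alpha)$ are disjoint knots in $M$, and $\phi^k$ carries the filling solid torus and its core $c_\alpha$ to the filling solid torus and its core $c_\beta$. The automorphism of $H_1(T)$ induced by $\phi^k$ has finite order.*

## §3 From a homeomorphism to a link

We now apply this to an arbitrary non-trivial knot $K\subseteq S^3$, with exterior $E$, meridian $\mu$ and longitude $\lambda$. Let $p\ge1$ and $q\ge Q$ be coprime, and put
$$\alpha=p\mu+q\lambda,\qquad\beta=-p\mu+q\lambda .$$
Let $M$ be the piece of the JSJ decomposition of $E$ which contains $T=\partial E$. By [JS] and geometrization, $M$ is a hyperbolic manifold, a torus knot exterior, a cable space, or a composing space (the product of $S^1$ and a planar surface with at least three boundary circles). We first dispose of torus knots and cables. The way in which surgery affects the JSJ decomposition is as in [La2] and [So].

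**Lemma 4.** *If $M$ is a torus knot exterior or a cable space, then $E(\alpha)$ and $E(\beta)$ are not homeomorphic.*

**Proof:** Here $K$ is an $(r,s)$ torus knot, or the $(r,s)$ cable of a non-trivial knot $J$, with $s\ge2$. The Seifert fibers of $M$ have slope $rs$ on $T$. Replacing $K$ by its mirror image, we may assume that $r>0$. The fibration of $M$ extends over the two fillings, and the cores are fibers of multiplicities
$$a=|qrs-p|\quad\text{and}\quad b=qrs+p .$$
We have $1\le a<b$ and $b\ge7$.

If $K$ is a torus knot, then $E(\beta)$ fibers over the hyperbolic orbifold $S^2(r,s,b)$, so its Seifert fibration is unique. Since $E(\alpha)$ fibers over $S^2(r,s,a)$, the two are not homeomorphic.

For cables we first note that surgery with denominator at least $Q$, on any non-trivial knot, does not increase the number of JSJ tori. If the outermost piece is hyperbolic, then its meridional filling is not. (This filling is either $S^3$, or a submanifold of $S^3$ whose complementary components are non-trivial knot exteriors. In the second case it has compressible boundary, since $S^3$ contains no incompressible torus.) So the surgery fills this piece to a hyperbolic manifold, by Lemma 1 and the 6-theorem. If the outermost piece is Seifert fibered, then the filled piece is also. Unless the filled piece is a solid torus, the old JSJ tori therefore remain incompressible and cut the manifold into hyperbolic and Seifert fibered pieces, and the JSJ collection is minimal among such collections. The filled piece is a solid torus only for a cable, when the core has multiplicity one. The surgery is then a surgery on the companion with a larger denominator [Go], and the assertion follows by induction on the number of tori.

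Now let $K$ be a cable, and let $t$ be the number of JSJ tori of $E$. The manifold $M(\beta)$ fibers over a disk with cone points of orders $s$ and $b$. Since $b\ge3$, this is its only Seifert fibration, and it extends that of $M$. So $E(\beta)$ has exactly $t$ JSJ tori.

If $a=1$, then $E(\alpha)$ is $p/(qs^2)$ surgery on $J$, and has at most $t-1$ JSJ tori. If $a\ge2$ and $E(\alpha)\cong E(\beta)$, then all $t$ tori must be JSJ tori of $E(\alpha)$. The two lists of JSJ pieces then agree except for $M(\alpha)$ and $M(\beta)$, and so $M(\alpha)\cong M(\beta)$. This is impossible, since $a\ne b$. ∎

In the remaining cases a homeomorphism between the two surgeries gives the following structure. A *cyclic link* for $(K,p/q)$ is a link $K\cup L_1\cup\dots\cup L_{m-1}$ in $S^3$, with $m\ge1$, together with an orientation-reversing homeomorphism $g$ from its exterior to itself, such that

- $g^i(\alpha)$ is the meridian of $L_i$, for $1\le i<m$, and
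- $g^m$ carries $T$ to $T$, and the slope $\alpha$ to the slope $\beta$.

**Proposition 5.** *If there is an orientation-reversing homeomorphism $\phi:E(\alpha)\to E(\beta)$, then there is a cyclic link for $(K,p/q)$ such that $g^m$ acts with finite order on $H_1(T)$.*

**Proof:** By Lemma 4, $M$ is hyperbolic or a composing space. In the first case $M(\mu)$ is not hyperbolic, while $M(\alpha)$ and $M(\beta)$ are, as we saw in the last proof. In the second case the fiber slope on $T$ is $\mu$. Then each of $M(\alpha)$ and $M(\beta)$ has at least two boundary tori, and a Seifert fibration, unique up to isotopy, which extends that of $M$. Its only singular fiber is the core, of multiplicity $q$. In both cases the JSJ tori of $E(\alpha)$ and of $E(\beta)$ are those of $E$, and we isotope $\phi$ to carry JSJ pieces to JSJ pieces.

All of the pieces other than $M(\alpha)$ and $M(\beta)$ are common to the two manifolds. Since $\phi$ induces a bijection between two finite sets of pieces, there is a $d\ge1$ such that $\phi(M(\alpha)),\dots,\phi^{d-1}(M(\alpha))$ are distinct pieces of $E$ other than $M$, and $\phi^d(M(\alpha))=M(\beta)$. Let $\psi:M(\alpha)\to M(\beta)$ be the restriction of $\phi^d$.

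We claim that $\psi$ satisfies the conclusion of Proposition 3. If $M$ is hyperbolic, this is that proposition. If $M$ is a composing space, the uniqueness of the fibration lets us isotope $\psi(c_\alpha)$ to $c_\beta$, so we may take $k=1$. Multiply the induced automorphism of $H_1(T)$ by a sign, to get an automorphism $h$ with $h(\alpha)=\beta$. Since $h$ preserves the fiber slope, $h(\mu)=\pm\mu$. If $h(\mu)=\mu$, then $q\,h(\lambda)=q\lambda-2p\mu$, which is impossible because $q$ does not divide $2p$. So $h(\mu)=-\mu$ and $h(\lambda)=\lambda$, and $h$ has finite order.

The isotopy of $\psi$ is supported in the interior of $M(\beta)$, so it extends to an isotopy of $\phi$. This changes $\phi$ only on the piece $\phi^{d-1}(M(\alpha))$. Put $m=dk$. Then $L_i=\phi^i(c_\alpha)$, for $1\le i<m$, are disjoint knots in $E$, and $\phi^m(c_\alpha)=c_\beta$. We let $g$ be the restriction of $\phi$ to the exterior of $K\cup L_1\cup\dots\cup L_{m-1}$. On $T$ we have $g^m=\psi^k$. ∎

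## §4 Homology of a cyclic link

We now show that a cyclic link with more than one component forces $p=1$. The only tool we need is the following classical fact.

**Theorem [Mi].** *An element of $GL_m(\mathbb Z)$ which has finite order, and is congruent to the identity modulo an integer $n\ge3$, is the identity.*

**Proposition 6.** *Let $p\ge1$ and $q\ge2$ be coprime. Suppose that $(K,p/q)$ has a cyclic link with $m>1$ components, such that $g^m$ acts with finite order on $H_1(T)$. Then $p=1$, $m$ is odd, and $\operatorname{lk}(K,L_i)=0$ for all $i$.*

**Proof:** Let $N$ be the exterior of the link. We use square brackets for classes in $H_1(N)$, and also write $g$ for the induced automorphism of $H_1(N)$. Put $e_i=g^i[\alpha]$ for $0\le i\le m$. Then $e_1,\dots,e_{m-1}$ are oriented meridians of the $L_i$, and $e_m=\eta[\beta]$, where $\eta=\pm1$. The group $H_1(N)$ is free abelian with basis $[\mu],e_1,\dots,e_{m-1}$, and
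$$[\lambda]=\sum_{i=1}^{m-1}\operatorname{lk}(K,L_i)\,e_i .$$

Let $H\subseteq H_1(N)$ be the subgroup with basis $p[\mu],e_1,\dots,e_{m-1}$. Since $[\lambda]$ lies in the span of $e_1,\dots,e_{m-1}$, we may replace the first element of this basis by $[\alpha]$, or by $[\beta]$. So $e_0,\dots,e_{m-1}$ and $e_1,\dots,e_m$ are both bases of $H$, and $g$ restricts to an automorphism of $H$. Some positive power of $g$ fixes $e_0$, by our hypothesis on $H_1(T)$. That power then fixes every $e_i$, so $g$ has finite order on $H$.

Now
$$(1+\eta g^m)e_0=[\alpha]+[\beta]=2q[\lambda]\in2qH .$$
Applying powers of $g$, we find that $(1+\eta g^m)H\subseteq2qH$. So $-\eta g^m$ is an automorphism of $H\cong\mathbb Z^m$ which has finite order and is congruent to the identity modulo $2q\ge4$. By Minkowski's theorem it is the identity. Hence $[\lambda]=0$, and the linking numbers vanish.

It follows that $e_0=p[\mu]$, and so $e_1=p\,g[\mu]$. But $m>1$, so $e_1$ belongs to a basis of $H_1(N)$. Therefore $p=1$.

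Finally, $\lambda$ is the only slope on $T$ which is null-homologous in $N$, so $g^m$ preserves it. If $m$ were even, $g^m$ would act on $H_1(T)$ as an element of $SL_2(\mathbb Z)$ of finite order with a real eigenvector, that is, as $\pm1$. It could not then carry the slope $\alpha$ to the slope $\beta$. ∎

A cyclic link with $m=1$ is an orientation-reversing homeomorphism of $E$. By [GL] it preserves the meridian, and so $K$ is amphichiral. In the other direction, the homeomorphism $g$ of any cyclic link carries the slopes $\alpha,g(\alpha),\dots,g^{m-1}(\alpha)$ to the slopes $g(\alpha),\dots,g^{m-1}(\alpha),\beta$. It therefore extends to an orientation-reversing homeomorphism from $E(\alpha)$ to $E(\beta)$. Since the unknot is amphichiral, Propositions 5 and 6 together give our main result.

**Theorem 7.** *There is a constant $Q$ with the following property. Let $K$ be any knot in $S^3$, and let $p\ge1$ and $q\ge Q$ be coprime. Then there is an orientation-reversing homeomorphism from $S^3_{p/q}(K)$ to $S^3_{-p/q}(K)$ if and only if one of the following holds:*

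*(i) $K$ is amphichiral;*

*(ii) $p=1$, and $(K,1/q)$ has a cyclic link with an odd number $m\ge3$ of components, each $L_i$ having linking number zero with $K$.*

*In particular, the chirally cosmetic surgery conjecture holds for the pair of slopes $\pm p/q$ whenever $p\ge2$ and $q\ge Q$.*

**Corollary 8.** *Fix a slope $r=p/q$, in lowest terms, with $|p|\ge2$ and $q\ge Q$. Then a knot $K$ is isotopic to its mirror image $\overline K$ if and only if $S^3_r(K)$ and $S^3_r(\overline K)$ are homeomorphic as oriented manifolds.*

## §5 Concluding remarks

The constant $Q$ is effective, since the constants $L$ and $\epsilon_0$ of [HK2] and [FPS1] are. We have made no attempt to make it small.

The two hypotheses on the slope play different roles. The condition $p\ge2$ is used only in §4, where the contradiction is that a meridian is divisible by $p$. When $p=1$ this argument gives no contradiction, and we make no claim about the conjecture for the slopes $\pm1/q$, beyond the description in Theorem 7(ii).

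The condition $q\ge Q$, on the other hand, is needed only to produce the cyclic link, since Proposition 6 holds for all $q\ge2$. It is natural to try to run the construction of §2 for a fixed denominator and a large numerator. The difficulty is that the bound $|\mu_i|\le6$ then no longer forces $\alpha_i$ and $\beta_i$ to be long. The cusp shapes might shear a little along the meridian at each drilling, until one of these slopes becomes short. We do not know how to rule this out, and so we are left with the following.

**Question.** *Can the constant $Q$ in Corollary 8 be taken to be $2$?*

## References

[Ad] C. Adams, *Waist size for cusps in hyperbolic 3-manifolds*, Topology 41 (2002).

[Ag] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000).

[BB] J. Brock and K. Bromberg, *On the density of geometrically finite Kleinian groups*, Acta Math. 192 (2004).

[BHW] S. Bleiler, C. Hodgson and J. Weeks, *Cosmetic surgery on knots*, Geom. Topol. Monogr. 2 (1999).

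[FPS1] D. Futer, J. Purcell and S. Schleimer, *Effective bilipschitz bounds on drilling and filling*, Geom. Topol. 26 (2022).

[FPS2] D. Futer, J. Purcell and S. Schleimer, *Excluding cosmetic surgeries on hyperbolic 3-manifolds*, preprint (2024).

[GL] C. Gordon and J. Luecke, *Knots are determined by their complements*, J. Amer. Math. Soc. 2 (1989).

[GMT] D. Gabai, R. Meyerhoff and N. Thurston, *Homotopy hyperbolic 3-manifolds are hyperbolic*, Ann. of Math. 157 (2003).

[Go] C. Gordon, *Dehn surgery and satellite knots*, Trans. Amer. Math. Soc. 275 (1983).

[HK1] C. Hodgson and S. Kerckhoff, *Universal bounds for hyperbolic Dehn surgery*, Ann. of Math. 162 (2005).

[HK2] C. Hodgson and S. Kerckhoff, *The shape of hyperbolic Dehn surgery space*, Geom. Topol. 12 (2008).

[HPW] K. Hayden, L. Piccirillo and L. Wakelin, *Dehn surgery functions are never injective*, preprint (2025).

[IIS] K. Ichihara, T. Ito and T. Saito, *Chirally cosmetic surgeries and Casson invariants*, Tokyo J. Math. 44 (2021).

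[IJ] K. Ichihara and I. D. Jong, with an appendix by H. Masai, *Cosmetic banding on knots and links*, Osaka J. Math. 55 (2018).

[It] T. Ito, *On LMO invariant constraints for cosmetic surgery and other surgery problems for knots in $S^3$*, Comm. Anal. Geom. 28 (2020).

[JS] W. Jaco and P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. Amer. Math. Soc. 220 (1979).

[La1] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000).

[La2] M. Lackenby, *Every knot has characterising slopes*, Math. Ann. 374 (2019).

[Ma] Y. Mathieu, *Closed 3-manifolds unchanged by Dehn surgery*, J. Knot Theory Ramifications 1 (1992).

[Mi] H. Minkowski, *Zur Theorie der positiven quadratischen Formen*, J. Reine Angew. Math. 101 (1887).

[OA] OpenAI, *Purely cosmetic surgery on knots in the three-sphere*, preprint (2026), github.com/openai/math.

[Ro] Y. Rong, *Some knots not determined by their complements*, in Quantum Topology, World Scientific (1993).

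[So] P. Sorya, *Characterizing slopes for satellite knots*, Adv. Math. 450 (2024).

[Va] K. Varvarezos, *Heegaard Floer homology and chirally cosmetic surgeries*, preprint (2021).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
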